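\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Dsg}{\mathrm{D}_{\mathrm{sg}}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
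\newcommand{\Kb}{\mathrm{K}^{\mathrm{b}}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cu}{\mathcal{U}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\cx}{\mathcal{X}}
\renewcommand{\t}[1]{\textnormal{#1}}

\begin{document}
\title[Singularity categories and dual graphs]{Singularity categories, blow-ups and dual graphs of rational surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\emph{2020 Mathematics Subject Classification:} 14J17, 14F08, 13C14, 18G80}
\thanks{\emph{Keywords:} singularity categories, rational surface singularities, McKay correspondence, special Cohen--Macaulay modules, contraction algebras.}

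\begin{abstract}
We classify rational surface singularities with reduced fundamental cycle up to equivalence of their singularity categories: the dual graph of the minimal resolution is a complete invariant. Thus a cyclic quotient singularity is determined among normal surface singularities by its singularity category, whereas there are families of arbitrarily large dimension along which even the dg singularity category is constant. For every rational surface singularity, we show that factoring out the shifts of the residue field yields the singularity categories of the points of the blow-up, and we deduce that the singularity category determines the multiplicities of all infinitely near singular points.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper asks how much of a rational surface singularity $R$ is remembered by its singularity category $\Dsg(R):=\Db(\md R)/\Kb(\proj R)$. For Gorenstein $R$ the answer is Auslander's McKay correspondence \cite{Aus}: the Auslander--Reiten quiver is the double of the dual graph of the minimal resolution, and this determines $R$. For the other rational singularities, Iyama--Wemyss \cite{IW2} and Iyama--Kalck--Wemyss--Yang \cite{IKWY} found a relative version, using Frobenius structures on the special Cohen--Macaulay modules. Their triangulated categories are sums of ADE singularity categories \cite[4.10]{IKWY}, and so record only configurations of $(-2)$-curves.

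The category $\Dsg(R)$ itself is of a different nature. Already for the cone over the twisted cubic, its morphism spaces are infinite dimensional and it has no indecomposable objects, so there is no quiver to read off. We show that the whole dual graph can nevertheless be recovered when the fundamental cycle is reduced, and that in this case nothing else can. The hypothesis means that each exceptional curve $E_i$ meets at most $-E_i^2$ others, so every tree occurs, with any sufficiently negative labels.

\begin{thm}(=\ref{only if}, \ref{if})\label{main intro}
Let $R$ be a rational surface singularity with reduced fundamental cycle, and let $R'$ be any normal surface singularity. The following are equivalent.\\
\t{(1)} $\Dsg(R)$ and $\Dsg(R')$ are triangle equivalent.\\
\t{(2)} The dg singularity categories of $R$ and $R'$ are quasi-equivalent over $k$.\\
\t{(3)} $R'$ is rational, and has the same dual graph as $R$.
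\end{thm}

Over $\mathbb{C}$, condition (3) says that the links are homeomorphic as oriented manifolds \cite{Neu}. So for these singularities, the singularity category and the topological type carry the same information. The two directions of \ref{main intro} have contrasting consequences.

\begin{cor}(=\ref{quotient}, \ref{families})\\
\t{(1)} A normal surface singularity whose singularity category is equivalent to that of a cyclic quotient singularity $R$ is isomorphic to $R$.\\
\t{(2)} For each $n\geq4$ there are rational surface singularities of multiplicity $n$, depending on $n-3$ moduli, whose dg singularity categories are all quasi-equivalent.
\end{cor}

Part (2) should be compared with the theorem of Hua--Keller \cite{HK} that an isolated hypersurface singularity of given dimension is determined by its dg singularity category. The closest earlier work on (1) is that of Kalck--Karmazyn \cite{KK}, who identified the singularity category of each cyclic quotient surface singularity with that of a finite dimensional algebra. For further singular equivalences between non-Gorenstein rings, see \cite{Kal,KP}.

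The proof of \ref{main intro} rests on two results which hold for all rational surface singularities. The first says that the singularity category knows how to blow up. We write $\cd^+:=\add\{k[n]\mid n\in\mathbb{Z}\}\subseteq\Dsg(R)$, where $k$ is the residue field.

\begin{thm}(=\ref{factor}, \ref{descend}, \ref{finite})\label{blow intro}
Let $R$ be a rational surface singularity, and let $R_q$ be the completed local rings at the singular points $q$ of the blow-up of its maximal ideal. Then\\
\t{(1)} There is an additive equivalence $\Dsg(R)/[\cd^+]\simeq\bigoplus_q\Dsg(R_q)$ which commutes with the shift functors.\\
\t{(2)} If $R$ is not Gorenstein and $R'$ is rational, every triangle equivalence $\Dsg(R)\simeq\Dsg(R')$ preserves $\cd^+$.\\
\t{(3)} $\Dsg(R)$ determines the number of exceptional curves, and the tree of infinitely near singular points with their multiplicities. In particular, it determines the dual graph up to finitely many possibilities.
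\end{thm}

When the blow-up is Gorenstein, the right hand side of (1) is one of the categories of \cite{IKWY}. The second result concerns the factor $B$ of the reconstruction algebra by the idempotent corresponding to $R$. Following Donovan--Wemyss \cite{DW}, we call this finite dimensional algebra the \emph{contraction algebra}.

\begin{thm}(=\ref{contraction})
The dg singularity category of a rational surface singularity is determined by $B$, together with the self-intersection number attached to each simple $B$-module.
\end{thm}

We do not obtain a classification when the fundamental cycle is non-reduced. In that case \ref{main intro} fails as stated, since the singularity category can detect a cross-ratio (\ref{cross ratio}), and we do not know whether the finite ambiguity in \ref{blow intro}(3) actually occurs.

Our method is to write $\Dsg(R)$ as a direct limit of Krull--Schmidt categories, as was done for algebras with radical square zero by Chen \cite{Che} and Smith \cite{Smi}, and then to study finitely presented functors on it. Functors on stable categories were used for related purposes by Matsui--Takahashi \cite{MT}. Split Grothendieck groups of these functors give finite dimensional vector spaces, without preferred bases, and linear maps between them. In \S\ref{inverse} we recover the graph from these maps.

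\medskip
\noindent\emph{Conventions and notations.} The field $k$ is algebraically closed of characteristic zero. A \emph{normal surface singularity} is a non-regular complete local normal noetherian $k$-algebra of dimension two with residue field $k$. Dual graphs are labelled by self-intersection numbers. Anything attached to a second singularity $R'$ carries a prime. We write $gf$ for $f$ followed by $g$. For an additive category $\cb$, the finitely presented contravariant functors form the category $\md\cb$, which contains $\cb$ as the representable functors, and $[\cx]$ is the ideal of morphisms factoring through a subcategory $\cx$. A \emph{graded equivalence} is an additive equivalence which commutes with the shift up to natural isomorphism; it need not be exact or $k$-linear. A \emph{graded subcategory} is a full subcategory closed under finite sums, summands and all shifts.

\section{The singularity category as a direct limit}

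From now on $R$ is a rational surface singularity with maximal ideal $\m$, and $Y\to\Spec R$ is its minimal resolution. We write $\{E_i\}_{i\in I}$ for the exceptional curves, $\Gamma$ for the dual graph, and $Z=\sum r_iE_i$ for the fundamental cycle, and set
\[
b_i:=-E_i^2\geq2,\qquad z_i:=-Z\cdot E_i\geq0.
\]
We use the following facts from \cite{Art,Lip} without comment. Line bundles on $Y$ are determined by their degrees on the $E_i$, and $\m\co_Y=\co_Y(-Z)$. The multiplicity of $R$ is $\mu=-Z^2=K_Y\cdot Z+2$, and $R$ is Gorenstein precisely when $\mu=2$. We have $\chi(\co_Z)=1$, and $\chi(\co_D)\geq1$ for every non-zero effective exceptional cycle $D$. Finally, $H^2$ vanishes on $\coh Y$, so that $H^1$ is right exact.

\subsection{Bundles on the minimal resolution}

Let $\cv$ be the category of vector bundles $\cn$ on $Y$ such that $H^1(\cn)=0$ and $\cn^\vee$ is globally generated. These are the duals of the bundles attached to the special Cohen--Macaulay modules.

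\begin{prop}\label{known}
\t{(1)} $\cv=\add(\co_Y\oplus\bigoplus_{i\in I}\cn_i)$, where $\cn_i$ is indecomposable of rank $r_i$ and $c_1(\cn_i)\cdot E_j=-\delta_{ij}$. The bundle $\co_Y\oplus\bigoplus\cn_i$ is tilting.\\
\t{(2)} The functor $H^0\colon\cv\to\md R$ is fully faithful, and its essential image consists of the first syzygies of maximal Cohen--Macaulay modules.
\end{prop}
\begin{proof}
For (1) see \cite[1.2]{Wun} and \cite[\S3.5]{VdB}. For (2) see \cite[3.2]{Wem} and \cite[2.7]{IW1}.
\end{proof}

Put $\ca:=\cv/[\co_Y]$ and $B:=\End_\ca(\bigoplus\cn_i)$, and let
\[
\cc:=\{F\in\coh Y\mid H^0(F)=H^1(F)=0\}.
\]
Each $F\in\cc$ is supported on the exceptional curves, and we write $|F|$ for its cycle. For $\cg\in\coh Y$, let $\cg^{\gl}$ be the subsheaf generated by global sections. The next lemma is standard (compare \cite{VdB,BB}).

\begin{lemma}\label{null}
\t{(1)} $\cc$ is closed under kernels, cokernels and extensions, and $F\mapsto\Hom_Y(-,F)$ is an equivalence $\cc\simeq\md\ca$. The simple objects are $S_i:=\co_{E_i}(-1)$, and $\dim\Hom_Y(\cn_i,F)$ is the coefficient of $E_i$ in $|F|$.\\
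\t{(2)} If $H^1(\cg)=0$, then $\cg/\cg^{\gl}$ is the largest quotient of $\cg$ in $\cc$. In particular, $\cg$ is globally generated if and only if $\Hom_Y(\cg,S_i)=0$ for all $i$.
\end{lemma}
\begin{proof}
(1) The image of a morphism in $\cc$ has no $H^0$, being a subsheaf, and no $H^1$, being a quotient. The closure properties follow. For $F\in\cc$ and $\cn\in\cv$, the sheaf $\cn^\vee\otimes F$ is a quotient of a sum of copies of $F$, so $\Ext^{>0}_Y(\cn,F)=0$. Thus the tilting equivalence takes $\cc$ into $\md\ca$. Conversely, an object of $\md\ca$ corresponds to a complex with no hypercohomology. As $H^2=0$, its cohomology sheaves lie in $\cc$, and by the previous sentence they vanish outside degree zero. The last assertions hold since $\cn_j|_{E_i}\cong\co(-\delta_{ij})\oplus\co^{r_j-1}$.\\
(2) The sheaves $\cg^{\gl}$ and $\cg$ have the same cohomology, and any map from $\cg$ to an object of $\cc$ kills all global sections.
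\end{proof}

We identify $\ca$ with the projective objects of $\cc$ by $\cn\mapsto\cn/\cn^{\gl}$, and write $P_i$ for the image of $\cn_i$. Let
\[
G:=\bigoplus_{i\in I}\RR e_i\qquad\text{and}\qquad K:=\bigoplus_{i\in I}\RR E_i
\]
be the split Grothendieck group of $\ca$ and the Grothendieck group of $\cc$, with real coefficients, where $e_i=[P_i]$. Define
\[
c\colon G\to K,\quad e_i\mapsto|P_i|,\qquad\qquad\rho\colon K\to G,\quad D\mapsto-\sum_i(D\cdot E_i)e_i.
\]
The map $\rho$ is bijective, since the intersection form is negative definite.

\subsection{The syzygy functor}

By \ref{known}(2), $\ca$ is a full subcategory of the stable category of $\md R$, and the syzygy functor restricts to a functor $T\colon\ca\to\ca$. We also write $T$ for its right exact extension to $\cc$.

Suppose that a morphism $\varphi\colon\cu_1\to\cu_0$ in $\cv$ is surjective on global sections. Its image has the same cohomology as $\cu_0$, so its cokernel lies in $\cc$ and its kernel has no $H^1$. Objects of $\cc$ have no non-zero subsheaves of finite length, so the image is locally free. Hence $\ker\varphi$ is a subbundle of $\cu_1$, and so lies in $\cv$. In particular, generators of $H^0(\cn)$ give an exact sequence
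\begin{equation}\label{T}
0\to T\cn\to\co_Y^{a}\to\cn^{\gl}\to0.
\end{equation}

\begin{prop}\label{four term}
\t{(1)} The functor $T\colon\cc\to\cc$ is exact.\\
\t{(2)} For each $F\in\cc$ there is an exact sequence
\[
0\to TF\to Q_2\to Q_1\to Q_0\to F\to0
\]
with $Q_n\in\ca$, and for every such sequence $[Q_0]-[Q_1]+[Q_2]=\rho|F|$.\\
\t{(3)} We have $\rho c=1+T$ and $\rho T=T\rho$.
\end{prop}
\begin{proof}
Present $F$ by a morphism $\varphi\colon\cu_1\to\cu_0$ in $\cv$. After adding copies of $\co_Y$ to $\cu_1$, it is surjective on global sections, with cokernel $F$ and kernel $\cu_2\in\cv$. Taking $H^0$ gives a short exact sequence of $R$-modules. Its long exact sequence of stable Hom groups is a projective resolution
\[
\cdots\to TQ_2\to TQ_1\to TQ_0\to Q_2\to Q_1\to Q_0\to F\to0,
\]
where $Q_n$ is the image of $\cu_n$ in $\ca$, and the maps repeat under $T$ up to sign. Exactness at $TQ_1$ shows that the first left derived functor of $T$ vanishes, proving (1). The cokernel of $TQ_1\to TQ_0$ is $TF$, which gives the sequence in (2). For this sequence the formula follows from additivity of $c_1$, since $[Q_n]=-\sum(c_1(\cu_n)\cdot E_i)e_i$. It follows for any other by Schanuel's lemma and the Krull--Schmidt property. For the first equality in (3), take $F=Q_0$ projective, $Q_1=0$ and $Q_2=TF$. For the second, apply $T$ to the sequence in (2).
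\end{proof}

For a category $\cb$ with an endofunctor $T$, let $\cb[T^{-1}]$ be the direct limit of $\cb\xrightarrow{T}\cb\xrightarrow{T}\cdots$. Its objects are symbols $T^{-n}X$, and
\[
\Hom(T^{-n}X_1,T^{-m}X_2)=\varinjlim_j\Hom_\cb(T^{j-n}X_1,T^{j-m}X_2).
\]
Applying this construction to the syzygy functor on the stable category of $\md R$ gives $\Dsg(R)$ \cite{KV,Bel}. Third syzygies lie in $\ca$, so
\[
\cd:=\Dsg(R)=\ca[T^{-1}],\qquad[-1]=T.
\]
Any finite diagram in the limit comes from $\cb$ after applying a power of $T$. It follows that $\cd$ is idempotent complete, that $\md\cd=\cc[T^{-1}]$, and that the Grothendieck groups of these categories are the corresponding direct limits.

\section{Relationship to the blow-up}

In \S\ref{factoring} we compute $T$ in terms of the blow-up of $\m$. In \S\ref{recognising} we show that the resulting description is respected by graded equivalences.

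Put $I^+:=\{i\in I\mid z_i>0\}$ and $z:=\rho(Z)=\sum z_ie_i$. By Tyurina \cite{Tyu}, the blow-up $X$ of $\m$ is the normal surface obtained from $Y$ by contracting the $E_i$ with $i\notin I^+$. Its singular points $q$ thus correspond to the connected components $\Gamma_q$ of $\Gamma\setminus I^+$. The completed local ring $R_q$ is rational, with minimal resolution $Y_q=Y\times_X\Spec R_q$ and dual graph $\Gamma_q$. We write $\cc_q$, $\cd_q$, $G_q$ and so on for the objects attached to $R_q$.

Repeating this gives the finite tree of \emph{infinitely near singular points} $p$, in which we include the closed point of $\Spec R$. Each has a multiplicity $\mu_p$ and a fundamental cycle $Z_p=\sum r_{p,i}E_i$, which we view on $Y$. The cycles $Z_p$ are pairwise orthogonal, and $Z_p^2=-\mu_p$. The fundamental cycle of any connected subgraph is at most $Z$, and $K_Y$ is nef, so $\mu_p\leq\mu$.

For $J\subseteq I$, let $\cc_J\subseteq\cc$ be the Serre subcategory generated by the $S_j$ with $j\in J$. If $J$ is connected, this is the category $\cc$ of the rational singularity obtained by contracting $J$. We put $\cc^0:=\cc_{I\setminus I^+}=\bigoplus_q\cc_q$.

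\subsection{Factoring out the residue field}\label{factoring}

\begin{lemma}\label{key}
Let $\cn\in\cv$ have no trivial summand, let $P^0$ be its largest quotient in $\cc^0$, and put $\cg:=\ker(\cn\to P^0)$. Then $\cn^{\gl}=\cg(-Z)$.
\end{lemma}
\begin{proof}
A section of $\cn$ is a map $\cn^\vee\to\co_Y$ which is not a split epimorphism. Since $\cn^\vee$ is globally generated, its image lies in $\m\co_Y$. Thus $H^0(\cn)=H^0(\cn(-Z))$, and this equals $H^0(\cg(-Z))$ because $P^0(-Z)\in\cc^0$. It remains to show that $\cg(-Z)$ is globally generated.

We have $H^1(\cg)=0$, and hence $H^1(\cg(-Z))=0$ since $\co_Y(-Z)$ is globally generated. By \ref{null}(2) we must show that $\Hom_Y(\cg,\co_{E_i}(-1-z_i))=0$ for all $i$. If $z_i>0$, the image of a non-zero map would be a quotient of $\cg$ with non-zero $H^1$. If $z_i=0$, then $\Hom_Y(P^0,S_i)=\Hom_Y(\cn,S_i)$, and $\Ext^1_Y(P^0,S_i)=0$ since $P^0$ is projective in $\cc^0$. Hence $\Hom_Y(\cg,S_i)=0$.
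\end{proof}

\begin{prop}\label{numerics}
\t{(1)} $|P_i|=\sum_pr_{p,i}Z_p$ for all $i\in I$. If $i\in I^+$, then $P_i=\cn_i|_Z$ and $Te_i=r_iz-e_i$.\\
\t{(2)} The map $T$ on $K$ is the transpose of the map $T$ on $G$, and is given by
\[
T(D)=-D-\sum_p(D\cdot Z_p)Z_p.
\]
It has one eigenvalue $\mu_p-1$ for each $p$, and its other eigenvalues are $-1$.\\
\t{(3)} If $T$ preserves $\add\{P_j\mid j\in J\}$, then it preserves $\cc_{I\setminus J}$.
\end{prop}
\begin{proof}
By \ref{key}, $|P_i|=r_iZ+|P_i^0|$. Here $P_i^0$ is zero if $i\in I^+$, and is the projective cover of $S_i$ in $\cc_q$ if $i\in\Gamma_q$. So (1) follows by induction and \ref{four term}(3). In particular $c$, like $\rho$, has a symmetric matrix. By \ref{four term}(3), $T=\rho c-1$ on $G$ and $T=c\rho-1$ on $K$. This gives (2), the eigenvalues being read off from the orthogonality of the $Z_p$. Part (3) follows by transposing.
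\end{proof}

Thus $T$ is invertible on $G$ and $K$. So these are also the split Grothendieck group of $\cd$ and the Grothendieck group of $\md\cd$, with real coefficients. By \ref{four term}(2), a graded equivalence between the singularity categories of two rational surface singularities induces isomorphisms $G\to G'$ and $K\to K'$ commuting with $T$, $c$ and $\rho$. Note also that $T$ is faithful on $\cc$, being exact and non-zero on each simple.

By \ref{numerics}(1), $T$ preserves $\ca^+:=\add\{P_i\mid i\in I^+\}$. The kernel of the map $\co_Y^a\to\co_Y(-Z)$ given by generators of $\m$ lies in $\cv$, has class $z$, and corresponds to a second syzygy of $k$. Therefore
\[
\ca^+[T^{-1}]=\add\{k[n]\mid n\in\mathbb{Z}\}=\cd^+.
\]
We write $G^+\subseteq G$ for the span of the $e_i$ with $i\in I^+$.

\begin{thm}\label{factor}
Restriction of bundles from $Y$ to the $Y_q$ induces a graded equivalence
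\[
\Dsg(R)/[\cd^+]\simeq\bigoplus_q\Dsg(R_q).
\]
\end{thm}
\begin{proof}
Let $f\colon Y\to X$ be the contraction, and let $\cn\in\cv$ have no trivial summand. The Leray spectral sequence shows that $H^0(R^1f_*\cn)=0$, so $R^1f_*\cn=0$ and $\cn|_{Y_q}\in\cv_q$. The largest quotient of $\cn|_{Y_q}$ in $\cc_q$ is the $q$-component of $P^0$. So the restriction functor $\ca\to\bigoplus\ca_q$ sends a projective object of $\cc$ to its largest quotient in $\cc^0$. As for any idempotent in a finite dimensional algebra, this identifies $\ca/[\ca^+]$ with $\bigoplus\ca_q$.

Fix a trivialisation of $\co_Y(-Z)$ on $Y_q$. By \ref{key}, and \ref{null}(2) for $R_q$, it identifies $\cn^{\gl}|_{Y_q}$ with $(\cn|_{Y_q})^{\gl}$, naturally in $\cn$. The restriction of \eqref{T} to $Y_q$ remains exact on global sections, since $(T\cn)|_{Y_q}\in\cv_q$. It is therefore a sequence \eqref{T} for $\cn|_{Y_q}$. Hence restriction commutes with $T$, and we can pass to the direct limit.
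\end{proof}

\subsection{Recognising the residue field}\label{recognising}

The subcategory $\cd^+$ is a minimal non-zero graded subcategory, but there may be others. We need one more condition to single it out.

Let $\cx\subseteq\cd$ be a graded subcategory. It is determined by $J:=\{j\mid P_j\in\cx\}$, and the classes of its objects span $G_J:=\bigoplus_{j\in J}\RR e_j$. For $Q\in\cd$, put $\overline{Q}:=\Hom_\cd(-,Q)/[\cx](-,Q)$. By \ref{numerics}(3), if $Q\in\ca$ then $\overline{Q}$ is the image in $\md\cd$ of the largest quotient of $Q$ in $\cc_{I\setminus J}$.

\begin{defin}
We call $\cx$ \emph{admissible} if $\rho|\overline{Q}|\equiv(1+T)[Q]$ modulo $G_J$ for all $Q\in\cd$.
\end{defin}

This property is preserved by graded equivalences.

\begin{prop}\label{smallest}
If $R$ is not Gorenstein, then $\cd^+$ is the smallest non-zero admissible subcategory of $\cd$.
\end{prop}
\begin{proof}
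Since $|P_i|-|P_i^0|=r_iZ$ and $\rho(Z)\in G^+$, the subcategory $\cd^+$ is admissible. Let $\cx$ be non-zero and admissible. If $J$ meets $I^+$, it contains $I^+$ by \ref{numerics}(1). We suppose that $J\cap I^+=\emptyset$, and show that $\mu=2$.

Let $D$ be the real cycle supported on $I\setminus J$ with $D\cdot E_h=Z\cdot E_h$ for all $h\notin J$. For $i\in I^+$ we have $(1+T)e_i=r_i\rho(Z)$, so admissibility gives $|\overline{P_i}|=r_iD$. In particular $I^+$ lies in one connected component of $\Gamma\setminus J$. Contract this component, and for the rest of the proof let $p$ run over the infinitely near singular points of the resulting singularity. Applying \ref{numerics}(1) to it gives
\[
D=\sum_p\gamma_pZ_p,\qquad\text{where }r_{p,i}=\gamma_pr_i\text{ for all }i\in I^+.
\]
Fix $i\in I^+$, let $p$ be the last point with $r_{p,i}>0$, and put $\gamma:=\gamma_p$. Intersecting $D$ with $E_i$ and with $Z_p$, we obtain
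\[
z_i=-\gamma\,Z_p\cdot E_i\qquad\text{and}\qquad\gamma\mu_p=-Z\cdot Z_p=\sum_{h\in I^+}z_hr_{p,h}=\gamma\mu.
\]
So $\mu_p=\mu$, that is $K_Y\cdot(Z-Z_p)=0$. Since $Z-D$ is non-zero and orthogonal to $D$, we have $\gamma^2\mu\leq-D^2<\mu$, and so $\gamma<1$. Thus $E_i$ occurs in the effective cycle $Z-Z_p$, which forces $b_i=2$. Also $Z_p\cdot E_i=-z_i/\gamma<-1$. Hence
\[
\chi(\co_{Z_p-E_i})=\chi(\co_{Z_p})-\chi(\co_{E_i})+(Z_p-E_i)\cdot E_i=Z_p\cdot E_i+2\leq0.
\]
It follows that $Z_p=E_i$, and so $\mu=\mu_p=2$.
\end{proof}

\begin{lemma}\label{connected}
The additive category $\cd$ is indecomposable.
\end{lemma}
\begin{proof}
The algebra $B$ is connected, since $\Ext^1_Y(S_i,S_j)\neq0$ whenever $E_i$ meets a different curve $E_j$. Let $\varepsilon$ be an idempotent endomorphism of the identity functor of $\cd$, and put $P:=\bigoplus P_i$. For any $m$, the value of $\varepsilon$ on $P[m]$ is represented in $\End_\ca(T^nP)$ for large $n$. It is a central idempotent there, as $T$ is faithful. Every $P_i$ occurs in $T^nP$, because $T$ is invertible on $G$, so this idempotent is $0$ or $1$. Since $0\neq P[m-1]\in\add P[m]$, the value does not depend on $m$.
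\end{proof}

\begin{thm}\label{descend}
Let $R$ and $R'$ be rational, and let $\Phi\colon\Dsg(R)\to\Dsg(R')$ be a graded equivalence. Then $\mu=\mu'$ and $|I|=|I'|$, and the following hold.\\
\t{(1)} If $\mu=2$, then $\Gamma\cong\Gamma'$.\\
\t{(2)} If $\mu\geq3$, then $\Phi(\cd^+)=\cd'^+$, and $\Phi$ induces a bijection $q\mapsto q'$ between the singular points of the blow-ups, together with graded equivalences $\Phi_q\colon\Dsg(R_q)\to\Dsg(R'_{q'})$.
\end{thm}
\begin{proof}
We have $|I|=\dim G$, and $\mu-1$ is the largest eigenvalue of $T$. If $\mu=2$ then $T$ is already invertible on $\ca$, so $\md\cd=\cc$, and $\Gamma$ is given by the extensions between simple objects. Part (2) follows from \ref{smallest}, \ref{factor} and \ref{connected}.
\end{proof}

\begin{cor}\label{finite}
Among rational surface singularities, $\Dsg(R)$ determines the tree of infinitely near singular points with their multiplicities, and determines $\Gamma$ up to finitely many possibilities.
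\end{cor}
\begin{proof}
For the first statement, iterate \ref{descend}. For the second, note that $|I|$ is known and $b_i\leq K_Y\cdot Z+2=\mu$.
\end{proof}

\section{Recovering the dual graph}

The Grothendieck groups used so far come with no preferred bases, and we need finer invariants. They come from functors on $\cd^+$. Put $\cc^+:=\md\ca^+=\cc/\cc^0$, with real Grothendieck group $K^+=\RR^{I^+}$. By \ref{numerics}(3), $T$ induces an exact functor on $\cc^+$, and $\md\cd^+=\cc^+[T^{-1}]$.

\subsection{Second syzygies}

Let $\cs\subseteq\md\cd^+$ consist of the summands of kernels of morphisms between projective objects. Then $\cs=\cs_0[T^{-1}]$, where $\cs_0\subseteq\cc^+$ is defined in the same way.

\begin{lemma}\label{evaluation}
For $P\in\ca^+$ there is a functorial exact sequence of vector bundles on $Z$
\[
0\to TP\to H^0(P(-Z))\otimes_k\co_Z\to P(-Z)\to0.
\]
\end{lemma}
\begin{proof}
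Write $P=\cn|_Z$, where $\cn\in\cv$ has no trivial summand, and form \eqref{T} with a minimal set of generators. Every section of the subbundle $T\cn\subseteq\co_Y^a$ then vanishes on $Z$. So $T\cn$ has no trivial summand, and $TP=(T\cn)|_Z$. Since $\cn^{\gl}=\cn(-Z)$, restricting \eqref{T} gives $0\to TP\to\co_Z^a\to P(-Z)\to0$. This is the evaluation sequence, as $TP$ has no cohomology and $H^0(\co_Z)=k$.
\end{proof}

\begin{lemma}\label{nonreduced}
If $Z$ is not reduced, then $\cs$ has infinitely many graded subcategories.
\end{lemma}
\begin{proof}
Laufer's algorithm \cite{Lau} obtains $Z$ from $\sum E_i$ by repeatedly adding a curve whose intersection with the current cycle is $1$. The last curve $E_i$ to be added has $r_i\geq2$ and $z_i=b_i-1>0$. Let $y\in E_i$ be a closed point lying on no other exceptional curve. Taking stalks at $y$ is an exact functor $\cc^+\to\md\co_{Z,y}$, which sends projectives to free modules. Applying \ref{evaluation} to a projective resolution of $F\in\cc^+$ shows that $(TF)_y$ is a syzygy of $F_y$. Hence the condition that $F_y$ has finite projective dimension defines a graded subcategory $\cs(y)\subseteq\cs$.

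For another such point $x$, the ideal sheaf of $x$ in $Z$ lies in $\cc$. As $\co_{Z,x}$ is not regular, its second syzygy in $\cc^+$ lies in $\cs(y)$ if and only if $y\neq x$. So the $\cs(y)$ are distinct.
\end{proof}

\emph{For the rest of this section, $Z$ is reduced.} Then $b_i$ is the sum of $z_i$ and the valency of $i$.

\begin{defin}
A \emph{junction} is either a singular point $q$ of the blow-up, identified with $\Gamma_q$, or an edge of $\Gamma$ with both ends in $I^+$. For a junction $q$, let $\partial q\subseteq I^+$ be the set of vertices adjacent to it.
\end{defin}

Joining each junction $q$ to the elements of $\partial q$ gives a bipartite tree $\overline{\Gamma}$. Removing $q$ from $\Gamma$ leaves one connected component $\Gamma_{q,l}$ for each $l\in\partial q$. Let $\beta_q\colon I^+\to\partial q$ record the component in which a vertex lies. We call its fibres the \emph{branches} at $q$.

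If $q$ is a singular point, each $l\in\partial q$ has a unique neighbour $\nu(l)\in\Gamma_q$. The cycle $Z_q$ is reduced, and $-Z_q\cdot E_j=|\nu^{-1}(j)|$ for $j\in\Gamma_q$. Hence $\nu\colon\partial q\to I_q^+$ is surjective, and $\mu_q=|\partial q|$. In particular $|\partial q|\geq2$ for every junction.

\begin{lemma}\label{syzygies}
The indecomposable objects of $\cs_0$ are the $P_i$ for $i\in I^+$, together with one object $F_{q,l}$ for each junction $q$ and each $l\in\partial q$. The class of $F_{q,l}$ in $K^+$ is the indicator function of $\beta_q^{-1}(l)$. There is an exact sequence
\begin{equation}\label{Omega F}
0\to\bigoplus_{h\in\partial q\setminus l}F_{q,h}\to P_l\to F_{q,l}\to0,
\end{equation}
and an isomorphism
\begin{equation}\label{T F}
TF_{q,l}\cong\bigoplus_{h\in\partial q\setminus l}F_{q,h}\ \oplus\bigoplus_{i\in\beta_q^{-1}(l)}P_i^{\,z_i-\delta_{il}}.
\end{equation}
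\end{lemma}
\begin{proof}
For $i\in I^+$, the sheaf $P_i$ is the line bundle on $Z$ of degree $-1$ on $E_i$ and $0$ elsewhere. By \ref{null}(1), for $i,j\in I^+$ the space $\Hom(P_i,P_j)$ is spanned by a single map $a_{ij}$. If $i\neq j$, this is a section of a line bundle of degree $1$ on $E_i$, degree $-1$ on $E_j$, and degree $0$ elsewhere. So it vanishes identically on the component of $\Gamma\setminus\{i\}$ containing $j$, and on no other curve. Therefore $a_{jh}a_{ij}\neq0$ if and only if $j$ lies on the path from $i$ to $h$.

It follows that $\End(\bigoplus_{i\in I^+}P_i)$ is a monomial algebra. Each junction $q$ contributes an arrow $a_{lh}$ for all distinct $l,h\in\partial q$, and the relations are the composites of two arrows from the same junction. Let $F_{q,l}\in\cc^+$ be the image of $a_{lh}$. It has a basis given by the paths into $l$ which do not end with an arrow from $q$. So it is independent of $h$, has the stated class, and satisfies \eqref{Omega F}, which also shows that it lies in $\cs_0$. Over a monomial algebra, the kernel of a map between projectives is a direct sum of ideals generated by paths \cite[Theorem I]{ZH}. Here these ideals are the $P_i$ and the $F_{q,l}$.

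It remains to prove \eqref{T F}. Restricting \ref{evaluation} to $E_i$, for $i\in I^+$, and using Serre duality gives a functorial isomorphism
\[
\Hom(TP,S_i)\cong\Ext^1_{E_i}\bigl(P|_{E_i}(z_i),\co(-1)\bigr)\cong H^0\bigl(P|_{E_i}(z_i-1)\bigr)^*.
\]
So $\Hom(Ta_{lh},S_i)$ has rank $z_i-\delta_{il}$ if $i\in\beta_q^{-1}(l)$, and is zero otherwise. Hence $Ta_{lh}$ has as a direct summand the identity of the projective object displayed in \eqref{T F}. Write its image $TF_{q,l}$ as the sum of this projective and some $F\in\cs_0$. By \ref{numerics}(2), the class of $F$ is the indicator function of $I^+\setminus\beta_q^{-1}(l)$. So $F$ has no projective summand, and its summands partition this set into branches. A branch which contains some $h\in\partial q\setminus l$ but not $l$ must be a branch at $q$, and \eqref{T F} follows.
\end{proof}

In particular, $\cs$ has only finitely many graded subcategories. Those which are minimal among the ones strictly containing $\cd^+$ are, by \eqref{T F}, the subcategories $\cs_q$ generated by $\cd^+$ and the $F_{q,l}$ for a fixed junction $q$.

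\subsection{Linear invariants}

Let $m$ be a positive real function on a finite set, and for a function $f$ on this set put $\overline{f}:=\sum m_if_i/\sum m_i$. Define
\[
\Var_m(f):=\bigl(m_i(f_i-\overline{f})\bigr)_i.
\]
This is an isomorphism from the functions modulo constants to the vectors with sum zero, with inverse $w\mapsto(w_i/m_i)$. For a surjection $\varphi$ of finite sets, let $\varphi^*$ denote pullback and $\varphi_*$ summation over fibres. Then $\varphi_*\Var_m\varphi^*=\Var_{\varphi_*m}$.

Let $V$ be the quotient of $K^+$ by the constant functions, and let $W\subseteq G^+$ consist of the vectors with sum zero. These are the cokernel and the kernel of the map $G^+\to K^+$ induced by $c$. Let $A_q\subseteq\RR^{\partial q}$ consist of the vectors with sum zero, which we also identify with the functions modulo constants.

\begin{prop}\label{invariants}
Let $R$ and $R'$ be non-Gorenstein with reduced fundamental cycles. A graded equivalence $\Phi\colon\Dsg(R)\to\Dsg(R')$ induces a bijection $q\mapsto q'$ of junctions, extending that of \ref{descend}, and isomorphisms $V\to V'$, $W\to W'$ and $A_q\to A_{q'}$. These commute with the following maps.\\
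\t{(1)} $\Var_z\colon V\to W$.\\
\t{(2)} $\beta_q^*\colon A_q\to V$ and $\beta_{q*}\colon W\to A_q$.\\
\t{(3)} When $|\partial q|\geq3$, the maps $\nu_*\colon A_q\to W_q$ and $\nu^*\colon V_q\to A_q$. Here $V_q$ and $W_q$ are the spaces attached to $R_q$, on which $\Phi_q$ acts.
\end{prop}
\begin{proof}
Call a map \emph{invariant} if it commutes with the isomorphisms induced by $\Phi$. By \ref{descend}, $\Phi$ induces an equivalence $\cs\to\cs'$. It permutes the $\cs_q$, which defines $q\mapsto q'$. By \eqref{T F}, $T$ is invertible on the real split Grothendieck group of $\cs_0$. So the real split Grothendieck group $L$ of $\cs$ has basis the $e_i$, for $i\in I^+$, and the classes $f_{q,l}$ of the $F_{q,l}$. The subcategory $\cs_q$ spans the summand $\RR^{\partial q}$ of $L/G^+$, in which $A_q$ is the $(-1)$-eigenspace of $T$. This defines $A_q\to A_{q'}$.

(1) By Schanuel's lemma there is an invariant endomorphism $\omega$ of $L$, sending $[F]$ to $[F_1]-[P]$ for any exact sequence $0\to F_1\to P\to F\to0$ with $P$ projective. We have $\omega e_i=-e_i$ and $\omega f_{q,l}=\sum_{h\neq l}f_{q,h}-e_l$. Therefore
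\[
(T-\omega)e_i=z,\qquad(T-\omega)f_{q,l}=\sum_{i\in\beta_q^{-1}(l)}z_ie_i.
\]
Thus $T-\omega$ is the natural surjection $L\to K^+$ followed by the map $E_i\mapsto z_ie_i$, and so the latter is invariant. Composing it with the projection onto $W$ in the eigenspace decomposition $G^+=W\oplus\RR z$ gives $\Var_z$.

(2) The map $\beta_q^*$ is induced by $L\to K^+$. The map $-(1+\omega)$ kills $G^+$, and induces
\[
\delta_q\colon A_q\to W,\qquad\alpha\mapsto\sum_l\alpha_le_l.
\]
Now $\beta_{q*}\delta_s$ is the identity if $s=q$. It is zero otherwise, since then $\partial s$ lies in a single branch at $q$. As $\overline{\Gamma}$ is a tree, $\sum_q\dim A_q=|I^+|-1$. Hence $W=\bigoplus\delta_q(A_q)$, with projections $\beta_{q*}$.

(3) Let $j\colon\md\cd^+\to\md\cd$ be the right exact extension of the inclusion $\cd^+\subseteq\cd$. It induces an invariant map $L\to K$, and we consider
\[
\lambda:=\rho j-(T-\omega)\colon L\to G.
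\]
This kills $G^+$. By \eqref{Omega F}, the sheaf $jF_{q,l}$ is the cokernel of $\bigoplus_{h\neq l}P_h\to P_l$, so its cycle is the sum of the curves outside $\bigcup_{h\neq l}\Gamma_{q,h}$. If $q$ is an edge with ends $l$ and $h$, this gives $\lambda f_{q,l}=e_l-e_h\in G^+$. If $q$ is a singular point, it gives
\[
\lambda f_{q,l}=e_l-e_{\nu(l)}+\rho(Z_q)\equiv\sum_{h\neq l}e_{\nu(h)}\pmod{G^+},
\]
which is a non-zero element of the summand $G_q$ of $G/G^+$. This shows that our bijection of junctions extends that of \ref{descend}.

Suppose that $|\partial q|\geq3$, so that $R_q$ is not Gorenstein and $\Phi_q$ acts on $V_q$ and $W_q$. The invariant map $\widetilde{\nu}:=\delta_q-\lambda\colon A_q\to G$ sends $\alpha$ to $\sum\alpha_le_{\nu(l)}$, and reduces to $\nu_*$ modulo $G^+$. Given $\alpha$, let $D=\sum D_iE_i\in K_q$ be the unique cycle with $\rho(D)\equiv\widetilde{\nu}(\alpha)$ modulo $G^+$, and let $\overline{D}$ be its image in $V_q$. Then $\sum_lD_{\nu(l)}=-D\cdot Z_q=\sum\alpha_l=0$, and so
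\[
\widetilde{\nu}(\alpha)-\rho(D)=\sum_lD_{\nu(l)}e_l=\delta_q(\nu^*\overline{D}).
\]
As $\alpha$ varies, $D$ runs through a space of dimension $\dim W_q=\dim V_q$. If $\overline{D}=0$ then $D$ is constant on $I_q^+$, so $-D^2=\sum\alpha_lD_{\nu(l)}=0$ and $D=0$. Hence $\overline{D}$ runs through all of $V_q$, and the displayed formula shows that $\nu^*$ is invariant.
\end{proof}

\subsection{An inverse problem for trees}\label{inverse}

We cannot assume that the isomorphisms in \ref{invariants} permute coordinates, so the graph has to be built from traces and characteristic polynomials. For the sake of the induction, we allow any positive function in place of $z$.

\begin{prop}\label{trees}
In the setting of \ref{invariants}, let $m$ and $m'$ be positive real functions on $I^+$ and $I'^+$ with the same sum $M$, such that $\Phi\Var_m=\Var_{m'}\Phi$. Then there is an isomorphism of unlabelled trees $\Gamma\to\Gamma'$ which takes $I^+$ onto $I'^+$, and $m$ to $m'$.
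\end{prop}
\begin{proof}
We use induction on $|I|$. If there are no junctions, both trees are single vertices. Otherwise, for junctions $q$ and $s$ put
\[
m_q:=\beta_{q*}m,\qquad H_{qs}:=\beta_{q*}\Var_m\beta_s^*\colon A_s\to A_q.
\]
By \ref{invariants}, these maps are invariant, meaning that $\Phi$ carries them to the maps defined by $m'$. So are the numbers $|\partial q|=\dim A_q+1$. With respect to the standard inner products, which need not be invariant, $H_{sq}$ is the transpose of $H_{qs}$. For a function $a$ on $\partial q$, let $\langle a\rangle\in\End(A_q)$ be multiplication by $a$ followed by orthogonal projection to $A_q$. Then $H_{qq}^{-1}=\langle1/m_q\rangle$.

\medskip
\noindent\emph{Step 1. The multiset of values of $m_q$ is invariant.} Put $g(x):=\prod_l(x-1/m_q(l))$. By Cramer's rule, the characteristic polynomial of $\langle1/m_q\rangle$ is $|\partial q|^{-1}dg/dx$. This determines $g$, because $dg/dx$ takes the value $-Mg(0)$ at $x=0$.

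\medskip
\noindent\emph{Step 2. If $s\neq q$ and $\beta_q(\partial s)=\{l\}$, then $m_q(l)$ and $\langle\one_l\rangle$ are invariant.} Here $\one$ denotes an indicator function. We call such an $l\in\partial q$ \emph{marked}. Let $U_q\subseteq I^+$ be the complement of the branch at $q$ containing $\partial s$, and define $U_s$ symmetrically. These sets are non-empty and disjoint, and neither contains $l$. So if we put
\[
\xi_q:=\frac{m(U_q)}{M-m(U_q)},\qquad\xi_s:=\frac{m(U_s)}{M-m(U_s)},
\]
then $0<\xi_q\xi_s<1$.

Modulo constants, the map $H_{qq}^{-1}H_{qs}$ replaces a function by its $m$-averages over the branches at $q$. Functions pulled back from $\partial s$ are constant on $U_q$. So this map has image spanned by $\one_{U_q}$, and it sends $\one_{U_s}$ to $-\frac{m(U_s)}{M-m(U_q)}\one_{U_q}$. Consequently
\[
\Theta:=H_{qq}^{-1}H_{qs}H_{ss}^{-1}H_{sq}
\]
has rank one and trace $\xi_q\xi_s$, and its image is spanned by the projection $u\in A_q$ of $\one_l$. The map $\Theta H_{qq}^{-1}$ is symmetric, so is a multiple of $\langle\one_l\rangle=(u,-)u$. Evaluating at $H_{qq}u$, we find
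\[
\Theta H_{qq}^{-1}=\frac{M\tr\Theta}{m(U_q)(M-m(U_q))}\,\langle\one_l\rangle.
\]
Since $\tr\langle\one_l\rangle=1-1/|\partial q|$, both $m(U_q)(M-m(U_q))$ and $\langle\one_l\rangle$ are invariant. Thus $\xi_q$, and likewise $\xi_s$, is invariant up to inversion. Their product is invariant and less than one, so each of them is invariant. Hence so is $m_q(l)=M-m(U_q)$.

\medskip
\noindent\emph{Step 3. For distinct junctions $q,s,t$, the junction $q$ separates $s$ from $t$ if and only if $H_{st}=H_{sq}H_{qq}^{-1}H_{qt}$.} Pair the difference of the two sides with functions $f$ and $g$ pulled back from $\partial s$ and $\partial t$. The result is the sum over $l\in\partial q$ of $m_q(l)$ times the covariance of $f$ and $g$ on the branch $\beta_q^{-1}(l)$, with weights proportional to $m$. If $q$ separates $s$ from $t$, then on each branch one of $f$ and $g$ is constant, so the sum is zero. Otherwise $\partial s$ and $\partial t$ lie in one branch, and only that branch contributes. Take $f=\one_{U_s}$ and $g=\one_{U_t}$, for the sets attached in Step 2 to the pair $s,t$. These sets are disjoint and both meet the branch, so the covariance is negative.

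\medskip
\noindent\emph{Step 4. There is an isomorphism $\theta\colon\overline{\Gamma}\to\overline{\Gamma}{}'$ which extends $q\mapsto q'$ and takes $m$ to $m'$.} Two junctions have a common neighbour in $\overline{\Gamma}$ if and only if no third junction separates them. The vertices in $I^+$ with at least two neighbours correspond to the maximal sets of at least two junctions which are pairwise related in this way. So Step 3 defines $\theta$ on these vertices, which are exactly the marked elements of the sets $\partial q$. For such a vertex $i$ we have
\[
m_i=M-\sum_{q\,:\,i\in\partial q}(M-m_q(i)),
\]
which is invariant by Step 2. Every other $i\in I^+$ is a leaf attached to a single junction $q$, and $m_i=m_q(i)$. By Steps 1 and 2, the leaves at $q$ can be matched with those at $q'$ so as to preserve $m$. Any such matching completes the definition of $\theta$.

\medskip
\noindent\emph{Step 5. For a suitable matching of the leaves, $\theta$ extends over each $\Gamma_q$.} If $|\partial q|=2$, then $\Gamma_q$ is a chain of length $\dim G_q$ attached at its two ends, and so is $\Gamma'_{q'}$. In this case $\theta$ clearly extends.

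Suppose that $|\partial q|\geq3$. Choose $t_l>0$ for each marked $l$, and put $t_l=0$ for the others, in such a way that $a_l:=1/m_q(l)+t_l$ takes at each marked $l$ a value which it takes nowhere else. Choose $\tau>0$ transcendental over $\mathbb{Q}(a_l\mid l\in\partial q)$, and put $y_l:=1/(a_l+\tau)$. Transport $a$ and $y$ along $\theta$ to functions $a'$ and $y'$ on $\partial q'$. By Step 2,
\[
\Var_y^{-1}=H_{qq}^{-1}+\sum_lt_l\langle\one_l\rangle+\tau
\]
is invariant. By \ref{invariants}(3), so is $\Var_{\nu_*y}=\nu_*\Var_y\nu^*$. The functions $\nu_*y$ and $\nu'_*y'$ are positive with the same sum, so induction applied to $\Phi_q$ gives an isomorphism $\theta_q\colon\Gamma_q\to\Gamma'_{q'}$ such that
\[
\sum_{\nu(l)=j}\frac{1}{a_l+\tau}=\sum_{\nu'(h)=\theta_q(j)}\frac{1}{a'_h+\tau}\qquad\text{for all }j\in I_q^+.
\]
Since $\tau$ is transcendental, the same values of $a$ and $a'$ occur on the two sides, with the same multiplicities. So there is a bijection $\sigma\colon\partial q\to\partial q'$ with $a'\sigma=a$ and $\nu'\sigma=\theta_q\nu$. By the choice of the $t_l$, it agrees with $\theta$ on marked elements, and it preserves $m$ on the leaves. We use $\sigma$ to match the leaves at $q$. These choices are independent for different $q$, and with them $\theta$ and the $\theta_q$ glue to the required isomorphism.
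\end{proof}

The following is the main result of this section.

\begin{thm}\label{only if}
Let $R$ be rational with reduced fundamental cycle, and let $R'$ be any normal surface singularity. If there is a graded equivalence $\Dsg(R)\simeq\Dsg(R')$, then $R'$ is rational and has the same dual graph as $R$.
\end{thm}
\begin{proof}
Every object of $\Dsg(R')$ is a shift of a sum of images of the $P_i$. So its Grothendieck group is finitely generated, and hence so is its quotient, the class group of $R'$. This implies that $R'$ is rational (\cite[\S17]{Lip}, \cite[3.3]{DITV}). By \ref{descend}, we may assume that $\mu=\mu'\geq3$, and then $\cs\simeq\cs'$. Comparing \ref{nonreduced} with \ref{syzygies} shows that $Z'$ is reduced. By \ref{invariants}(1), we may apply \ref{trees} to $z$ and $z'$, which both have sum $\mu$. The resulting isomorphism preserves valencies and the $z_i$, and so it preserves the $b_i$.
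\end{proof}

\section{Relationship to relative singularity categories}

In this section we construct equivalences. Again $R$ is an arbitrary rational surface singularity. Consider the relative singularity category $\Delta:=\Db(\coh Y)/\thick(\co_Y)$, enhanced as a dg quotient. Put $S:=\bigoplus S_i$ and $\cn:=\bigoplus\cn_i$. By \cite[5.2]{IKWY}, derived global sections induce an equivalence
\begin{equation}\label{quotient Delta}
\Delta/\thick(S)\simeq\Dsg(R),
\end{equation}
and hence a quasi-equivalence of the dg enhancements.

\subsection{A dg model}

Let $\Pi$ be the dg endomorphism algebra of $\cn$ in $\Delta$. Since $\co_Y\oplus\cn$ is tilting, $\cn$ generates $\Delta$, and as a complex $\Pi$ is the cone of
\[
\Hom_Y(\co_Y,\cn)\otimes^{\mathbf{L}}_R\Hom_Y(\cn,\co_Y)\to\End_Y(\cn).
\]
Thus $H^{>0}\Pi=0$ and $H^0\Pi=B$. The $S_i$ correspond to the simple $B$-modules. Since $\Dsg(R)$ is idempotent complete, \eqref{quotient Delta} identifies it with the dg quotient of $\per\Pi$ by these modules. So it depends only on the quasi-isomorphism class of $\Pi$. We compute $\Pi$ by Koszul duality, following the method of Kalck--Yang \cite{KY}.

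\begin{prop}\label{model}
Let $Q$ be the double of the tree $\Gamma$, placed in degree zero. Then $\Pi$ is quasi-isomorphic to the completed dg path algebra obtained from $Q$ by adding $b_i-1$ loops $t_{i,s}$ of degree $-1$ at each vertex $i$. Each $dt_{i,s}$ lies in the square of the arrow ideal of $\widehat{kQ}$.
\end{prop}
\begin{proof}
We have $\Ext^1_Y(S_i,S_i)=0$, and $\dim\Ext^1_Y(S_i,S_j)=E_i\cdot E_j$ for $i\neq j$. By Serre duality, $\Ext^2_Y(S_i,S_j)\cong\Hom_Y(S_j,S_i\otimes\omega_Y)^*$ has dimension $(b_i-1)\delta_{ij}$, and the higher groups vanish.

Put $\mathsf{E}:=\RHom_Y(S,S)$. The contravariant dg functor $\Psi:=\RHom_Y(-,S)$ to $\mathsf{E}$-modules kills $\co_Y$, and so is defined on $\Delta$. Replace $\mathsf{E}$ by a strictly unital minimal $A_\infty$-model over $k^I$ (see \cite{Kel}). For degree reasons this model is augmented, and $\Psi\cn$, whose cohomology is $k^I$ in degree zero, is the augmentation module. Its derived endomorphism algebra is the dual of the bar construction, which is a dg algebra of the stated form. It remains to show that $\Psi$ is fully faithful on the shifts of $\cn$.

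For $F\in\thick(S)$ we have $\RHom_Y(\co_Y,F)=0$, and so
\[
\RHom_\Delta(\cn,F)=\RHom_Y(\cn,F)\cong\RHom_{\mathsf{E}}(\Psi F,\Psi\cn),
\]
as one checks on $F=S$. By \eqref{T}, there is a map $T\cn[1]\to\cn$ in $\Delta$ with cone in $\cc$. Iterating gives maps $T^n\cn[n]\to\cn$ with cones $F_n\in\thick(S)$. Both $\cn$ and $\Psi\cn$ have no self-extensions in positive degrees, and $T^n\cn\in\add\cn$. So in any fixed degree, replacing the target $\cn$ by $F_n$ changes neither side when $n$ is large. The assertion follows.
\end{proof}

\begin{thm}\label{contraction}
Let $R$ and $R'$ be rational surface singularities. Suppose that there is an isomorphism of $k$-algebras $B\cong B'$ such that the induced bijection $I\to I'$ preserves self-intersection numbers. Then $\Pi$ and $\Pi'$ are quasi-isomorphic, and so the dg singularity categories of $R$ and $R'$ are quasi-equivalent.
\end{thm}
\begin{proof}
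Use the models in \ref{model}, and let $\mathfrak{n}\subseteq\widehat{kQ}$ be the arrow ideal. After a conjugation, the isomorphism $B\cong B'$ preserves the vertex idempotents. It then lifts to a continuous map of completed path algebras, which is an isomorphism since it is one modulo $\mathfrak{n}^2$. So we may assume that the $dt_{i,s}$ and the $dt'_{i,s}$ generate the same closed ideal $\mathfrak{a}\subseteq\widehat{kQ}$.

At each vertex $i$, both families have $b_i-1$ members and span the $(i,i)$-component of $\mathfrak{a}/(\mathfrak{n}\mathfrak{a}+\mathfrak{a}\mathfrak{n})$. After an invertible linear change of the loops at $i$, we therefore have $dt'_{i,s}-dt_{i,s}\in\mathfrak{n}\mathfrak{a}+\mathfrak{a}\mathfrak{n}$. This difference is $du_{i,s}$, where $u_{i,s}$ is a possibly infinite linear combination of cycles at $i$ of degree $-1$ and length at least two. The continuous map fixing $\widehat{kQ}$ and sending $t'_{i,s}$ to $t_{i,s}+u_{i,s}$ is an isomorphism of dg algebras.
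\end{proof}

\subsection{Contraction algebras for reduced cycles}

Relations of the following kind appear in \cite{IW3} for certain star-shaped graphs.

\begin{prop}\label{B graph}
Suppose that $Z$ is reduced. Then $B$ is the factor of the path algebra $k[x]Q$, with $x$ central, by the following relations: each cycle which crosses an edge and returns is equal to $x$ at its base vertex, and $x=0$ at each vertex in $I^+$.
\end{prop}
\begin{proof}
Choose $x\in\m$ generating $\co_Y(-Z)$ at the nodes and generic points of $Z$. Its divisor is the sum of $Z$ and non-exceptional curves, each of which meets exactly one $E_i$. So an edge of $\Gamma$ with ends $i$ and $j$ splits this divisor as $D_i+D_j$, where $D_i$ is the part on the side of $i$. The divisor $D_j$ has degree $1$ on $E_i$, degree $-1$ on $E_j$, and degree $0$ elsewhere. Hence there are maps of line bundles $\alpha_{ij}\colon\cn_i\to\cn_j$ and $\alpha_{ji}\colon\cn_j\to\cn_i$ with divisors $D_j$ and $D_i$. After multiplying one of them by a unit of $R$, both composites equal $x$. If $i\in I^+$, then $x$ annihilates $P_i=\cn_i|_Z$. We thus have a homomorphism from the algebra in the statement to $B$.

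The quiver of $B$ is $Q$. A path from $i$ to a neighbour $j$ of length at least two contains a cycle, which is represented by an element of $\m$. So any map $\cn_i\to\cn_j$ representing an element in the square of the radical of $B$ vanishes on $Z$; note that maps factoring through $\co_Y$ do so by \ref{key}. Since $\alpha_{ij}$ does not vanish on $E_i$, the homomorphism is surjective.

Finally we compare dimensions. Given any $i$ and $j$, let $d$ be the distance from $I^+$ to the geodesic joining them. By the relations, the $(i,j)$-component of our algebra is spanned by the multiples of this geodesic by $1,x,\dots,x^d$. On the other hand, $I_q^+$ consists of the vertices of $\Gamma_q$ adjacent to $I^+$. By induction, the graphs $\Gamma_p$ obtained after $n$ blow-ups are the connected components of the set of vertices at distance at least $n$ from $I^+$. So $\dim\Hom(P_i,P_j)=\sum_pr_{p,i}r_{p,j}=d+1$ by \ref{numerics}(1).
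\end{proof}

This presentation depends only on the dual graph. Combining it with \ref{contraction} gives the following, which completes the proof of \ref{main intro}.

\begin{cor}\label{if}
Rational surface singularities with reduced fundamental cycle and the same dual graph have quasi-equivalent dg singularity categories.
\end{cor}

\section{Examples}

We give examples of both directions of \ref{main intro}, and then show that its hypothesis is needed.

\subsection{Quotient singularities}

\begin{cor}\label{quotient}
Let $R$ be a cyclic quotient singularity, or a non-cyclic quotient singularity whose central curve is not a $(-2)$-curve. If $R'$ is a normal surface singularity with $\Dsg(R')\simeq\Dsg(R)$, then $R'\cong R$.
\end{cor}
\begin{proof}
These singularities have reduced fundamental cycle, and are determined by their dual graphs \cite{Bri}. So the result follows from \ref{only if}.
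\end{proof}

In particular, the algebras attached in \cite{KK} to $\frac{1}{r}(1,a)$ and $\frac{1}{r'}(1,a')$ have equivalent singularity categories if and only if $r=r'$ and $a'\equiv a^{\pm1}$ modulo $r$.

\begin{example}
The dual graphs of $\frac{1}{53}(1,29)$ and $\frac{1}{53}(1,20)$ are the chains $(-2,-6,-5)$ and $(-3,-3,-7)$. Both singularities have three exceptional curves, multiplicity $9$, smooth blow-up and class group $\mathbb{Z}/53$, so neither \ref{finite} nor the class group separates them. Each has two junctions, and the functions $z$ are $(1,4,4)$ and $(2,1,6)$. The maps $H_{qq}$ of \S\ref{inverse} are the scalars $\frac{16}{9},\frac{40}{9}$ in the first case, and $\frac{28}{9},4$ in the second.
\end{example}

\subsection{Families of singular equivalences}

\begin{cor}\label{families}
For $n\geq4$ and distinct points $p_1,\dots,p_n\in\mathbb{P}^1$, the completion of
\[
\bigoplus_{d\geq0}H^0\bigl(\mathbb{P}^1,\co(\lfloor d/2\rfloor(p_1+\dots+p_n))\bigr)
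\]
is a rational surface singularity of multiplicity $n$. It determines the set $\{p_1,\dots,p_n\}$ up to automorphisms of $\mathbb{P}^1$, but its dg singularity category depends only on $n$.
\end{cor}
\begin{proof}
By \cite{Pin}, the minimal resolution has a central $(-n)$-curve, met by $n$ disjoint $(-2)$-curves at the points $p_i$. This graph is rational with reduced fundamental cycle, so \ref{if} applies.
\end{proof}

\subsection{A non-reduced fundamental cycle}

Consider the graph with a central $(-3)$-curve $E_0$ meeting four disjoint $(-3)$-curves $E_1,\dots,E_4$. It is rational, with $Z=2E_0+E_1+\dots+E_4$ and $I^+=I$. Any four distinct points of $E_0$ can occur as the points of intersection \cite{Pin}.

\begin{prop}\label{cross ratio}
For singularities with this dual graph, the $k$-linear category $\Dsg(R)$ determines the set of four points on $E_0$, up to automorphisms of $\mathbb{P}^1$.
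\end{prop}
\begin{proof}
We first recover $\Dsg(Z)$. Since $I^+=I$, all objects of $\cc$ are sheaves on $Z$, and $\RHom_Z(P_i,-)=\RHom_Y(\cn_i,-)$. Hence $\Db(\cc)$ embeds in $\Db(\coh Z)$, as the right orthogonal of the exceptional object $\co_Z$. The bundles $\co_Z$ and $P_i$ generate $\Perf Z$, so $\Db(\cc)/\Kb(\ca)\simeq\Dsg(Z)$. By \ref{evaluation}, $T$ acts on this category by the autoequivalence $F\mapsto F(-Z)[-1]$. Passing to the direct limit along $T$ therefore gives a triangle equivalence
\[
\Db(\md\cd)/\Kb(\cd)\simeq\Dsg(Z).
\]

As $Z$ is a divisor in the regular scheme $Y$, we have $F(Z)\cong F[2]$ in $\Dsg(Z)$. Since $\co_Z(-Z)$ is ample, every thick subcategory is closed under tensoring with $\Perf Z$. On a scheme with hypersurface singularities, such subcategories correspond by support to the specialisation closed subsets of the singular locus \cite[\S7]{Ste}, which here is $E_0$. So we recover the set of points $y\in E_0$, together with the Verdier quotients $\Dsg(\co_{Z,y})$.

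At the generic point this quotient is the category of finite dimensional vector spaces over $k(E_0)$, which gives the function field. For a closed point $y$, consider those $a\in k(E_0)$ such that some object of $\Dsg(\co_{Z,y})$, non-zero at the generic point, has an endomorphism which is generically multiplication by $a$. Endomorphism rings in this category are finite over the Gorenstein ring $\co_{Z,y}$, so such elements are integral over $\co_{E_0,y}$. They therefore form exactly the valuation ring $\co_{E_0,y}$. This recovers $E_0$ as a curve. Finally, the rank of $K_0(\Dsg(\co_{Z,y}))$ is one less than the number of components of $Z$ through $y$, which singles out the four points.
\end{proof}

\end{document}
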